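\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{assum}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}[theorem]{Remark}
\newtheorem{Exs}[theorem]{Examples}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sH}{\mathscr{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stability of compactified spacetimes]{Einstein evolution on manifolds with Ricci-flat fibres: Stability in four and more space dimensions}
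\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the vacuum Einstein equations near the product of Minkowski space $\R^{1+n}$ with a closed Ricci-flat manifold of special holonomy. We prove that this product is globally nonlinearly stable for every $n\geq4$. This extends a theorem of Andersson, Blue, Wyatt and Yau, which requires $n\geq9$ and initial data that are exactly Schwarzschild near infinity. In particular, the ten-dimensional spacetime $\R^{1+5}\times K3$ and the eleven-dimensional products of $\R^{1+4}$ with a Calabi--Yau threefold are stable. The difficulty in low dimensions is that the energy bounds the perturbation itself only on the orthogonal complement of the fibrewise harmonic tensors. We therefore measure the two components in different norms, in the manner of the split calculus of Grieser, Talebi and Vertman, and treat the harmonic one by a separate low energy estimate. The case $n=3$ is not covered.
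\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Setting of compactified spacetimes}

Consider a closed connected Ricci-flat Riemannian manifold $(K,k)$ of dimension $d\geq1$, and the Lorentzian product
\begin{equation}\label{product}
M=\R^{1+n}\times K,\qquad \hat g=-dt^2+dx^2+k .
\end{equation}
It solves the vacuum Einstein equations $\Ric=0$. A vacuum initial data set on $\R^n\times K$ consists of a Riemannian metric $\gamma$ and a second fundamental form $\kappa$ satisfying the constraint equations. The data of \eqref{product} are $\hat\gamma=dx^2+k$ and $\kappa=0$. The stability problem asks whether all nearby data evolve into a complete spacetime that settles down to $\hat g$. We answer this question for $n\geq4$.

\begin{Exs}\label{examples}
The main examples are the oriented manifolds $K$ whose universal cover is spin and carries a non-zero parallel spinor. We say that these have \emph{special holonomy}. They include flat tori, K3 surfaces, Calabi--Yau manifolds, and manifolds with holonomy $G_2$ or $\mathrm{Spin}(7)$. In supergravity and string theory one is interested in total dimension $1+n+d=10$ or $11$.
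\end{Exs}

We write $D=(\partial,\nabla)$ for the Levi-Civita connection of $\hat g$. Here $\partial$ stands for the derivatives in $(t,x)$ and $\nabla$ for the covariant derivative in $y\in K$. Using the Cartesian frame of $\R^{1+n}$, we regard tensors on $M$ as $(t,x)$-dependent sections of bundles over $K$. Their norms are taken with respect to $dt^2+dx^2+k$. In wave map gauge the linearized Einstein equations read
\begin{equation}\label{linear}
(\Box-L)h=0,\qquad \Box=-\partial_t^2+\sum_i\partial_{x_i}^2,\qquad L=\nabla^*\nabla-2\mathring R .
\end{equation}
The term $(\mathring Rh)_{ab}=R_{acbe}h^{ce}$ involves only the components along $K$, and on these $L$ is the Lichnerowicz Laplacian $\Delta_L$ of $k$. If $L\geq0$, then \eqref{linear} consists of finitely many wave equations, from $\ker L$, and infinitely many Klein--Gordon equations.

\medskip

If $K$ is a point, stability is due to Christodoulou and Klainerman \cite{CK}; see Lindblad and Rodnianski \cite{LR} for a proof in wave gauge and \cite{CCL} for higher dimensions. Penrose \cite{Pen} argued that spacetimes with compact extra dimensions should be classically unstable. For flat tori and $n=3$, Wyatt \cite{Wy} proved stability under perturbations that do not depend on $y$. Huneau, Stingo and Wyatt \cite{HSW} treated general perturbations of $\R^{1+3}\times S^1$.

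For curved fibres, the closest earlier result is that of Andersson, Blue, Wyatt and Yau \cite{ABWY}. They proved stability for $K$ with a parallel spinor and $n\geq9$, for data that coincide outside a compact set with the product of $K$ and a Schwarzschild slice. To our knowledge the range $3\leq n\leq8$ has remained open for every non-flat $K$. A non-flat Ricci-flat manifold has $d\geq4$, so this range contains all curved compactifications of total dimension $10$ or $11$. The contribution of this paper is to settle the cases $4\leq n\leq 8$, and to allow general asymptotically flat tails in the non-compact directions.

\subsection{Assumptions and the main result}

We list our assumptions and indicate where each one enters.

\begin{assum}\label{A1}
The Lichnerowicz Laplacian of $(K,k)$ on symmetric two-tensors is non-negative.
\end{assum}

This is linear stability. It makes the energy coercive, see Lemma \ref{coercive}.

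\begin{assum}\label{A2}
The number of non-compact space dimensions is $n\geq4$.
\end{assum}

This makes the decay rate $t^{-(n-1)/2}$ integrable, and is used in \eqref{cubic} and \eqref{source}.

\begin{assum}\label{A3}
If $n=4$, then $k$ is integrable: every trace-free and divergence-free element of $\ker\Delta_L$ is the derivative at $s=0$ of a smooth curve of Ricci-flat metrics $k_s$ with $k_0=k$.
\end{assum}

This is used only through Proposition \ref{block}, which removes the quadratic self-interaction of $\ker L$. For general systems of our type such a condition cannot be dropped, since $\Box w=w^2$ on $\R^{1+4}$ has solutions with arbitrarily small data that blow up \cite{YZ}.

\medskip

To state the last assumption, fix the integers
\begin{equation}\label{mN}
m=2n+d+2,\qquad N=2m+2,
\end{equation}
and put $\jx=(1+|x|^2)^{1/2}$ and $\bar D=(\partial_x,\nabla)$. Call a tensor field $T$ on $\R^n\times K$ \emph{fibrewise parallel} if $\nabla T=0$. For $\beta\geq0$ and $\ell\in\mathbb N_0$ define
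\begin{equation}\label{datanorm}
[T]_{\beta,\ell}=\inf\ \sum_{j\leq\ell}\sup\Bigl(\jx^{\beta+j}|\partial_x^jT'|+\jx^{N}|\bar D^jT''|\Bigr).
\end{equation}
The infimum runs over all smooth decompositions $T=T'+T''$ with $T'$ fibrewise parallel.

\begin{assum}\label{A4}
The vacuum data $(\gamma,\kappa)$ are smooth, and
\[
[\gamma-\hat\gamma]_{\frac n2,N+1}+[\kappa]_{\frac n2+1,N}\leq\eps .
\]
\end{assum}

Thus the fibrewise parallel part of the metric need only decay like $|x|^{-n/2}$, while the rest decays at a higher polynomial rate. The assumption is used in Proposition \ref{initial}. Since $n-2\geq n/2$, it admits Schwarzschild tails. It also admits the time-symmetric data obtained by making a small compactly supported perturbation of $\hat\gamma$ conformally scalar-flat. Indeed, the conformal factor is $\hat\gamma$-harmonic near infinity, so there it is the sum of a function $1+O(|x|^{2-n})$ of $x$ and an exponentially decaying term.

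\begin{theorem}\label{main}
Fix $\delta\in(0,\frac18]$ and let Assumptions \ref{A1}, \ref{A2} and \ref{A3} hold. There are $\eps_0,C>0$ with the following property. If $(\gamma,\kappa)$ satisfies Assumption \ref{A4} with $\eps\leq\eps_0$, then its maximal globally hyperbolic development is a smooth metric $g$ on $\R^{1+n}\times K$. It is causally geodesically complete to the future and to the past, and
\[
\sum_{j\leq2}|D^j(g-\hat g)|\leq C\eps\,(1+|t|+|x|)^{\delta-\frac{n-1}2}.
\]
\end{theorem}

Separate rates for the harmonic and the perpendicular part of $g-\hat g$ are given in Theorem \ref{detail}.

Every $K$ of special holonomy satisfies $\Delta_L\geq0$, by Dai, Wang and Wei \cite[Theorem 1.1]{DWW}. It is also integrable in the sense of Assumption \ref{A3}, by Ammann, Kr\"oncke, Weiss and Witt \cite{AKWW}; see also Nordstr\"om \cite{Nor}. For Calabi--Yau manifolds this goes back to the theorems of Yau and Bogomolov--Tian--Todorov. We obtain:

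\begin{Cor}
The conclusion of Theorem \ref{main} holds for every $K$ of special holonomy and every $n\geq4$. In particular it holds for $\R^{1+5}\times K3$, for $\R^{1+6}\times K3$, and for the product of $\R^{1+4}$ with any closed Calabi--Yau threefold.
\end{Cor}

\begin{Rem}
We do not prove stability for $n=3$. Both main estimates of this paper fail in that dimension, and one has to expect that the weak null structure used in \cite{LR,HSW} is needed. Nor do we treat slowly decaying tails in components that are not fibrewise parallel.
\end{Rem}

\subsection{Key points of the proof}

The space $\R^n\times K$ is the simplest manifold with a fibred boundary metric. Grieser, Talebi and Vertman \cite{GTV}, building on Grieser and Hunsicker \cite{GH}, analyze the Hodge Laplacian of such metrics at low energy by splitting off the fibrewise harmonic forms. On their complement the operator stays invertible at zero energy. On the harmonic forms it behaves like a Euclidean Laplacian, and this component is placed in a space with a weaker weight.

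We transfer this scheme to the Einstein equations. Write $g-\hat g=u+v$, with $u\in\ker L$ and $v\perp\ker L$ on each fibre. The energy controls $v$ in $L^2$, but only the derivatives of $u$. The nonlinearity, however, contains $u$ undifferentiated. We bound $u$ in a weighted $L^2$ space that allows growth like $t^\delta$, by a low energy estimate for $\Box$. For $n\geq5$ the two estimates close together. For $n=4$ they close except for one term, the harmonic part of the quadratic interaction of $u$ with itself. Integrability of $k$ forces this term to vanish.

The scaling vector field does not commute suitably with \eqref{linear}, so only the Poincar\'e fields are available. We use a foliation that is hyperboloidal in a cone strictly inside the light cone, and flat far out. It is uniformly spacelike, so the energy does not degenerate. It still yields the rate $t^{-n/2}$ in the interior, which is what the borderline case $n=4$ requires.

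Several tools are borrowed. The use of Poincar\'e fields on hyperboloids is due to Klainerman \cite{Kl}, and leaves that join hyperboloids to flat slices appear in the work of LeFloch and Ma \cite{LM}. For wave equations on $\R^{1+n}$ whose nonlinearity contains the undifferentiated unknown, the pairing of an energy estimate with an $L^2$ estimate, and the special role of the term $w^2$ when $n=4$, are known from H\"ormander \cite{Ho91}; see also Li and Zhou \cite{LZ}. The separation of zero and non-zero Fourier modes on a circle underlies \cite{HSW}.

\subsection{Structure of the paper}

Section \ref{sec:fund} sets up the foliation and the linear estimates. Section \ref{sec:gauge} reviews the reduced Einstein equations, and Section \ref{sec:split} displays their split structure. The main theorem is proved in Section \ref{sec:proof}. That proof uses a bound on the initial hypersurface, which is established in Section \ref{sec:data}.

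Throughout, $n\geq4$, and the constants implicit in $\lesssim$ depend only on $n$, $(K,k)$ and $\delta$. We place the initial data at $t=1$.

\section{Fundamentals of the vector field method}\label{sec:fund}

\subsection{A uniformly spacelike foliation}

Fix a smooth non-increasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\tau\geq1$ put
\[
f(s)=1+\int_0^s\frac{\chi(\sigma)\,\sigma}{\sqrt{1+\sigma^2}}\,d\sigma,\qquad
\Phi(\tau,x)=\tau+(1-\chi(\tau))\,\tau\,\bigl(f(|x|/\tau)-1\bigr).
\]
Then $1\leq f\leq\sqrt5$ and $0\leq f'\leq2/\sqrt5$. Monotonicity of $\chi$ gives $f(s)\geq1+\chi(s)(\sqrt{1+s^2}-1)$, and hence $f-sf'\geq1/\sqrt5$. It follows that
\begin{equation}\label{Phi}
\tau\leq\Phi\leq3\tau,\qquad|\partial_x\Phi|\leq\tfrac2{\sqrt5}<1,\qquad\tfrac1{\sqrt5}\leq\partial_\tau\Phi\lesssim1 .
\end{equation}
So the leaves $\Sigma_\tau=\{t=\Phi(\tau,x)\}$ foliate $\{t\geq1\}$, and $dt\,dx$ is comparable to $d\tau\,dx$. They are rotation invariant, and $\Sigma_1=\{t=1\}$. For $\tau\geq2$ and $|x|\leq\tau$, the leaf $\Sigma_\tau$ is the hyperboloid $t^2=\tau^2+|x|^2$.

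We identify $\Sigma_\tau$ with $\R^n$ by means of $x$. We write $\|\cdot\|$ for the norm of $L^2(\Sigma_\tau,dx)$, and $B_r$, $S_r$ for the ball and the sphere of radius $r$ in $\Sigma_\tau$. The weight $\rho=\tau+|x|$ is comparable to $t+|x|$.

\subsection{Vector fields and Sobolev inequalities}

Let $\Omega$ denote any of the rotations $x_i\partial_j-x_j\partial_i$ or boosts $t\partial_i+x_i\partial_t$, acting on Cartesian components. These fields commute with $\Box$, $\nabla$ and $L$, and $[\Omega,\partial]$ is a constant combination of the fields $\partial$. A \emph{monomial} is an operator
\[
Z=\partial^\alpha\Omega^I\nabla^j\quad\text{with }|I|\leq m .
\]
Its \emph{weight} is $|\alpha|+2|I|+j$. The double weight of $\Omega$ is used in Lemma \ref{coercive}. Reordering the factors of a monomial increases neither the weight nor the number of factors $\Omega$, and it preserves the number of factors $\partial$. For a tensor field $F$, let $|F|_\ell=\sum|ZF|$, the sum running over all monomials of weight at most $\ell$.

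\begin{Lemma}\label{sobolev}
Let $\ff=\bigl\||F|_N\bigr\|_{L^2(K)}$ and $\ff_*=\sup_K|F|_{m+2}$, which are functions of $(t,x)$. On $\Sigma_\tau$ we have, for $r\geq\tau$,
\begin{align}
\sup\nolimits_{B_\tau}\ff_*&\lesssim\tau^{-\frac n2}\|\ff\|_{L^2(B_\tau)},\label{S1}\\
\sup\nolimits_{S_r}\ff_*&\lesssim r^{-\frac{n-1}2}\|\ff\|_{L^2(S_r)},\label{S2}\\
\sup\nolimits_{S_r}\ff_*&\lesssim r^{-\frac{n-1}2}\|\ff\|_{L^2(B_{r+1}\setminus B_r)}.\label{S3}
\end{align}
\end{Lemma}

\begin{proof}
By the Sobolev inequality on $K$ it suffices to bound $F'=\nabla^jZF$ as a function with values in $L^2(K)$, where $j\leq d$ and $Z$ has weight at most $m+2$. By \eqref{mN}, applying up to $n$ further fields $\partial$ or $\Omega$ to $F'$ gives a combination of monomials of weight at most $N$ applied to $F$.

For $\tau\geq2$, the boosts are tangent to $B_\tau$ and equal $\sqrt{1+|\xi|^2}\,\partial_{\xi_i}$ in the coordinate $\xi=x/\tau$. So \eqref{S1} is the Sobolev inequality on the unit ball. For $\tau\leq2$ we use the fields $\partial$ instead. Estimate \eqref{S2} is the Sobolev inequality on the sphere, which needs at most $n-1$ rotations. To get \eqref{S3}, combine it with the Sobolev inequality on $[r,r+1]$; the radial derivative along the leaf is a bounded combination of the fields $\partial$.
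\end{proof}

For a function $q$ on $\Sigma_\tau$ define
\[
\|q\|_\sharp=\sup\Bigl\{\int|q||\psi|\,dx\ :\ \psi\in C_c^\infty(\R^n),\ \|\partial_x\psi\|_{L^2}\leq1\Bigr\}.
\]

\begin{Cor}\label{bilinear}
For $\beta,\beta'\in[0,\frac12]$ we have, on $\Sigma_\tau$,
\begin{align}
\ff_*&\lesssim\rho^{\beta-\frac{n-1}2}\|\rho^{-\beta}\ff\|,\label{decay}\\
\|q\,\ff_*\|_\sharp&\lesssim\tau^{\beta+\beta'-\frac{n-2}2}\,\|\rho^{-\beta'}q\|\,\|\rho^{-\beta}\ff\|.\label{sharp}
\end{align}
On $B_\tau$, the number $\frac{n-1}2$ in \eqref{decay} may be replaced by $\frac n2$.
\end{Cor}

\begin{proof}
The pointwise bounds follow from \eqref{S1} and \eqref{S3}. Now let $\|\partial_x\psi\|_{L^2}\leq1$. Hardy's inequality gives $\|\psi\|_{L^2(B_\tau)}\lesssim\tau$, so \eqref{S1} yields
\[
\int_{B_\tau}|q|\,\ff_*|\psi|\lesssim\tau^{1-\frac n2}\|q\|_{L^2(B_\tau)}\|\ff\|_{L^2(B_\tau)}.
\]
For a unit vector $\omega$, the Cauchy--Schwarz inequality gives
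\[
|\psi(r\omega)|^2\leq\frac{r^{2-n}}{n-2}\int_r^\infty|\partial_s\psi(s\omega)|^2s^{n-1}ds .
\]
Hence $\|\psi\|_{L^2(S_r)}\lesssim r^{1/2}$, and \eqref{S2} yields
\[
\int_{|x|\geq\tau}|q|\,\ff_*|\psi|\lesssim\int_\tau^\infty r^{1-\frac n2}\|q\|_{L^2(S_r)}\|\ff\|_{L^2(S_r)}\,dr .
\]
Insert the weights. Since $\beta+\beta'\leq\frac{n-2}2$, we obtain \eqref{sharp}.
\end{proof}

\subsection{Low energy estimate for the wave operator}

The next lemma bounds a wave itself, rather than its derivatives.

\begin{Lemma}\label{lowenergy}
Let $w(t,x)$ be smooth for $1\leq\tau\leq T$, and let $R\geq T$. Then
\begin{align*}
\|w\|_{L^2(\Sigma_T\cap B_R)}\lesssim{}&\|w\|_{L^2(\Sigma_1\cap B_{4R})}+\|\jx\partial_tw\|_{L^2(\Sigma_1\cap B_{4R})}\\
&+\int_1^T\bigl\|\Box w|_{\Sigma_\tau}\bigr\|_\sharp\,d\tau .
\end{align*}
\end{Lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(B_R)$ have $L^2$ norm one. Solve $\Box\psi=0$ with the Cauchy data $\psi=0$ and $(1-|\partial_x\Phi|^2)\partial_t\psi=\zeta$ on $\Sigma_T$. Since $\Phi(T,\cdot)\leq3T$, the function $\psi$ is supported in $|x|\leq4R$ for $1\leq\tau\leq T$. The energy
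\[
\int_{\Sigma_\tau}\Bigl(\tfrac12|\partial\psi|^2+(\partial_x\Phi\cdot\partial_x\psi)\,\partial_t\psi\Bigr)dx
\]
is conserved, and by \eqref{Phi} it is comparable to $\|\partial\psi\|^2$. So the gradient of $\psi$ along each leaf has $L^2$ norm $\lesssim1$.

The conormal derivative $\partial_t\psi+\partial_x\Phi\cdot\partial_x\psi$ equals $\zeta$ on $\Sigma_T$. Green's formula therefore reads
\[
\int_{\Sigma_T}w\zeta\,dx=\int_{\Sigma_1}(w\,\partial_t\psi-\psi\,\partial_tw)\,dx+\iint_{1\leq\tau\leq T}\psi\,\Box w\,dt\,dx .
\]
Use Hardy's inequality $\|\jx^{-1}\psi\|\lesssim1$ on $\Sigma_1$, and the definition of $\|\cdot\|_\sharp$ in the last term. Then take the supremum over $\zeta$.
\end{proof}

\section{Review of the Einstein equations in wave map gauge}\label{sec:gauge}

For a Lorentzian metric $g=\hat g+h$ put
\[
V^C=g^{AB}\bigl(\Gamma_{AB}^C(g)-\Gamma_{AB}^C(\hat g)\bigr),\qquad \cP(g)=-2\Ric(g)+\mathcal L_Vg .
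\]
The standard computation in \cite[Lemma 2.1]{Shi}, which does not depend on the signature, gives
\begin{equation}\label{reduced}
\cP(g)=g^{AB}D_AD_Bh+Q(h)(Dh,Dh)+\mathcal R(y,h).
\end{equation}
Here $Q$ is a sum of contractions of $Dh\otimes Dh$ with copies of $g$ and $g^{-1}$. The term $\mathcal R$ is a contraction of the curvature of $\hat g$ with $g$, $g^{-1}$ and $\hat g^{-1}$, and $\mathcal R(y,h)=2\mathring Rh+O(|h|^2)$.

If $Dh=0$, then $g$ and $\hat g$ have the same connection, so $\cP(g)=0$. As $\mathcal R$ is algebraic in $h$, we may freeze $(t,x)$ and conclude that
\begin{equation}\label{parallel}
\mathcal R(y,h)=0\quad\text{whenever }\nabla h=0 .
\end{equation}
In particular $L$ annihilates fibrewise parallel tensors.

Given $(\gamma,\kappa)$, we prescribe $h_0=h|_{t=1}$ and $h_1=\partial_th|_{t=1}$ by
\begin{equation}\label{gaugedata}
\begin{gathered}
h_0=\gamma-\hat\gamma,\qquad (h_1)_{ij}=2\kappa_{ij},\qquad (h_1)_{00}=-2\tr_\gamma\kappa,\\
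(h_1)_{0l}=\gamma^{ij}\bigl(D_i\gamma_{jl}-\tfrac12D_l\gamma_{ij}\bigr),
\end{gathered}
\end{equation}
where $i,j,l$ refer to $\R^n\times K$. These choices give $V=0$ at $t=1$.

Fix $\eps_1\in(0,1)$ so small that, whenever $|h|\leq\eps_1$, the hypersurfaces $\Sigma_\tau\times K$ are uniformly spacelike for $g$, and $g$-causal vectors have length at most twice their $t$-component. We use two classical facts, see \cite[Chapter 6]{Ho97} and \cite[Chapters 9, 12 and 14]{Ri}.

\begin{enumerate}
\item[(F1)] For smooth compactly supported data with $|h_0|<\eps_1/2$, the equation $\cP(\hat g+h)=0$ has a smooth solution with $|h|<\eps_1$ on a maximal region $1\leq\tau<T_*$. It has compact support on each leaf. If $|h|\leq\eps_1/2$ and $|Dh|+|D^2h|$ is bounded on that region, then $T_*=\infty$. Two solutions whose data agree for $|x|\leq R$ agree for $|x|\leq R-2(t-1)$.
\item[(F2)] If $(\gamma,\kappa)$ satisfies the vacuum constraints and $\cP(g)=0$ with the data \eqref{gaugedata}, then $V=0$ and $\Ric(g)=0$ on the domain of dependence of $\{t=1\}$.
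\end{enumerate}

\section{Reduced Einstein operator, split structure}\label{sec:split}

By \eqref{reduced}, the equation $\cP(\hat g+h)=0$ has the form
\begin{equation}\label{system}
(\Box-L)h+\cN(h)=0,\qquad \cN(h)=H^{AB}D_AD_Bh+\cN'(h),
\end{equation}
where $H=g^{-1}-\hat g^{-1}$ and $\cN'(h)=Q(h)(Dh,Dh)+\mathcal R(y,h)-2\mathring Rh$. Let $\cN_2(h,h)$ be the quadratic part of $\cN$, written as a symmetric bilinear expression. Let $\cN_2^K$ be the sum of those terms of $\cN_2$ that contain no derivative $\partial$.

\subsection{Splitting into fibrewise harmonic and perpendicular tensors}

Let $\sH=\ker L$, a finite-dimensional space of smooth sections over $K$. Let $\Pi$ be the $L^2(K)$-orthogonal projection onto $\sH$, and write
\[
h=u+v,\qquad u=\Pi h .
\]
The operator $\Pi$ is smoothing on $K$ and commutes with $\partial$, $\Omega$ and $L$.

Let $\mu,\nu$ refer to $\R^{1+n}$ and $a,b$ to $K$. The operator $L$ acts on $h_{\mu\nu}$ as the scalar Laplacian, on $h_{\mu a}$ as $\nabla^*\nabla$, and on $h_{ab}$ as $\Delta_L$. So an element of $\sH$ consists of constants $c_{\mu\nu}$, parallel one-forms $\theta_\mu$, and a tensor $\sigma\in\ker\Delta_L$. On a Ricci-flat manifold $\Delta_L$ commutes with trace and divergence. Hence $\sigma$ has constant trace and parallel divergence. A divergence is orthogonal to all parallel one-forms, so $\sigma$ is divergence-free.

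Under Assumption \ref{A1} we have $L\geq0$. Ellipticity then gives, for $F\perp\sH$,
\begin{equation}\label{gap}
\|F\|_{H^1(K)}^2\lesssim\la LF,F\ra_{L^2(K)},\qquad \|F\|_{H^{j+2i}(K)}\lesssim\|L^iF\|_{H^j(K)} .
\end{equation}

\subsection{Vanishing of the harmonic block}

\begin{Prop}\label{block}
If $k$ is integrable, then $\Pi\,\cN_2^K(u,u)=0$ for all $u\in\sH$.
\end{Prop}

\begin{proof}
Let $u=(c_{\mu\nu},\theta_\mu,\sigma)$, viewed as a translation invariant tensor on $M$. Apply integrability to the trace-free part of $\sigma$, and rescale the resulting metrics to account for the trace. This gives Ricci-flat metrics $k_s=k+s\sigma+O(s^2)$. Let $\theta_\mu(s)$ be the $k_s$-harmonic representative of the class $[\theta_\mu]$. It depends smoothly on $s$, and it is $k_s$-parallel by Bochner's formula. Put
\[
g_s=-dt^2+dx^2+k_s+s\,c_{\mu\nu}dx^\mu dx^\nu+s\bigl(dx^\mu\otimes\theta_\mu(s)+\theta_\mu(s)\otimes dx^\mu\bigr).
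\]
This tensor is parallel for the product metric $-dt^2+dx^2+k_s$. The two metrics thus have the same connection, so $\Ric(g_s)=0$ and $\cP(g_s)=\mathcal L_{V(g_s)}g_s$.

Moreover $g_s=\hat g+su+O(s^2)$, where $u$ is divergence-free and has constant trace. The linearization of $V$ is $\operatorname{div}u-\frac12d\tr u=0$. Thus $V(g_s)=s^2Y+O(s^3)$ for a translation invariant vector field $Y$, and
\[
\cP(g_s)=s^2\mathcal L_Y\hat g+O(s^3).
\]
The components of $\mathcal L_Y\hat g$ are $0$, $\nabla_aY_\mu$ and $\nabla_aY_b+\nabla_bY_a$. Integration by parts on $K$, together with the description of $\sH$ above, shows that $\Pi\mathcal L_Y\hat g=0$.

On the other hand $g_s$ is translation invariant and $\Pi L=0$. Therefore $\Pi\cP(g_s)=s^2\,\Pi\cN_2^K(u,u)+O(s^3)$. Comparing the two expansions proves the claim.
\end{proof}

\subsection{Split norms}

We measure $h$ by the following functions of $(t,x)$:
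\begin{align*}
\se&=\bigl\||\partial h|_N+|v|_{N+1}\bigr\|_{L^2(K)},&\se_*&=\sup\nolimits_K\bigl(|\partial h|_{m+2}+|v|_{m+2}\bigr),\\
\sw&=\bigl\||h|_{N+1}\bigr\|_{L^2(K)},&\sw_*&=\sup\nolimits_K|h|_{m+2},\\
\su&=\sum\nolimits_{|I|\leq m}\|\Omega^Iu\|_{L^2(K)}.
\end{align*}
The function $\se$ is the part that the energy controls, while $\sw$ measures the whole of $h$. Corollary \ref{bilinear} applies to each of the pairs $(\se,\se_*)$ and $(\sw,\sw_*)$.

Since $\Pi$ is smoothing, $\sw$ and $\sw_*$ also bound the corresponding norms of $u$ and $v$. A monomial without a factor $\partial$, applied to $u$, is bounded by a multiple of $\su$. Therefore
\begin{equation}\label{splitnorm}
\se\lesssim\sw\lesssim\se+\su .
\end{equation}
We shall commute the equation with the operators
\[
\Lambda=\partial^\alpha\Omega^IL^i,\qquad |I|\leq m,\quad |\alpha|+2|I|+2i\leq N .
\]

\begin{Lemma}\label{coercive}
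Under Assumption \ref{A1}, the function $\se^2$ is comparable to
\[
\sum_\Lambda\Bigl(\|\partial\Lambda h\|_{L^2(K)}^2+\la L\Lambda h,\Lambda h\ra_{L^2(K)}\Bigr).
\]
\end{Lemma}

\begin{proof}
We have $\la L\Lambda h,\Lambda h\ra=\la L\Lambda v,\Lambda v\ra$. By \eqref{gap}, the sum is thus comparable to $\sum_\Lambda\bigl(\|\partial\Lambda h\|_{L^2(K)}^2+\|\Lambda v\|_{H^1(K)}^2\bigr)$. This is $\lesssim\se^2$.

Conversely, this expression bounds the contribution of $|\partial u|_N$, because all Sobolev norms on $\sH$ are equivalent. It remains to bound $Zv$ for $Z=\partial^\alpha\Omega^I\nabla^j$ of weight at most $N+1$. We use \eqref{gap} in three cases.
\begin{itemize}
\item If $j=2i+1$, then $Zv$ is bounded by $\|\Lambda v\|_{H^1(K)}$ with $\Lambda=\partial^\alpha\Omega^IL^i$.
\item If $j=2i$ and $\alpha\neq0$, then $\partial^\alpha\Omega^IL^i$ has the form $\partial\Lambda$.
\item If $j=2i$ and $\alpha=0$, then the weight of $Z$ is even, hence at most $N$. So $\Omega^IL^i$ is itself one of the operators $\Lambda$.\qedhere
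\end{itemize}
\end{proof}

\subsection{Estimates for the nonlinear terms}

Put
\[
P_h=g^{AB}D_AD_B+2\mathring R=\Box-L+H^{AB}D_AD_B .
\]

\begin{Lemma}\label{nonlinear}
Let $h$ solve \eqref{system} with $\sw_*\leq\eps_1$. For all $\Lambda$ and all $|I|\leq m$,
\begin{equation}\label{NL1}
\|P_h\Lambda h\|_{L^2(K)}+\|\Box\Omega^Iu\|_{L^2(K)}\lesssim\sw\,\sw_* .
\end{equation}
If $k$ is integrable, then also
\begin{equation}\label{NL2}
\|\Box\Omega^Iu\|_{L^2(K)}\lesssim\se\,\sw_*+\sw\,\se_*+\sw\,\sw_*^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Consider a product of a bounded coefficient with $p\geq2$ factors $Z_1h,\dots,Z_ph$. Suppose that each weight is at most $N+1$ and that the weights add up to at most $N+2$. All factors except one then have weight at most $m+2$. The $L^2(K)$ norm of the product is therefore $\lesssim\sw\,\sw_*^{p-1}$.

Since $\Lambda$ commutes with $\Box-L$, we have
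\[
P_h\Lambda h=-\Lambda\cN'(h)+[H^{AB}D_AD_B,\Lambda]h,\qquad \Box\Omega^Iu=-\Pi\,\Omega^I\cN(h).
\]
By the Leibniz rule, $\Lambda\cN'(h)$ is a sum of products as above. So is the commutator. Indeed, $\Lambda$ has scalar principal symbol, so in each term either a derivative falls on $H$, or a commutator of two derivatives lowers the weight. Finally, $\Omega^I\cN(h)$ is such a sum with total weight at most $2m+2=N$. This proves \eqref{NL1}.

For \eqref{NL2}, note that $\Omega^I(\cN-\cN_2)(h)$ has only products with $p\geq3$, and so contributes $\sw\,\sw_*^2$. Next,
\[
\cN_2(h,h)=\cN_2^K(u,u)+\cN_2^K(v,2u+v)+(\cN_2-\cN_2^K)(h,h).
\]
The projection of the first term vanishes at every $(t,x)$, by Proposition \ref{block}. After applying $\Omega^I$, each remaining term has one factor $Z_1v$ or $Z_1\partial h$, and one factor $Z_2h$, $Z_2u$ or $Z_2v$. The two weights add up to at most $N$. If $Z_1$ has weight at most $m+2$, the term is $\lesssim\se_*\sw$. Otherwise $Z_2$ has weight at most $m+2$, and the term is $\lesssim\se\,\sw_*$.
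\end{proof}

\section{Global existence, proof of main theorem}\label{sec:proof}

In this section Assumptions \ref{A1}, \ref{A2} and \ref{A3} are in force, and $0<\delta\leq\frac18$. On the leaf $\Sigma_\tau$ we use the split norm
\[
X(\tau)=\|\se\|+\|\rho^{-\delta}\sw\| .
\]

\subsection{The a priori estimate}

\begin{Prop}\label{apriori}
There are $A_0,C_0>0$, independent of $T$, with the following property. Let $h$ be a smooth solution of \eqref{system} for $1\leq\tau\leq T$, with compact support on each leaf. Suppose that
\begin{equation}\label{initbound}
\sw\leq\eta\jx^{-\frac n2},\qquad\se\leq\eta\jx^{-\frac n2-1}\qquad\text{on }\Sigma_1,
\end{equation}
and that $X(\tau)\leq A\leq A_0$ for $1\leq\tau\leq T$. Then $X(T)\leq C_0(\eta+A^{3/2})$.
\end{Prop}

\begin{proof}
The proof has three steps. We derive pointwise decay, then bound the energy, and finally bound the harmonic component.

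\medskip

\noindent\textbf{Step 1: Pointwise decay.}
By \eqref{decay},
\begin{equation}\label{pointwise}
\se_*\lesssim A\rho^{-\frac{n-1}2},\qquad\sw_*\lesssim A\rho^{\delta-\frac{n-1}2}.
\end{equation}
We choose $A_0\leq1$ so small that this forces $\sw_*\leq\eps_1/2$. Since $n\geq4$ and $\delta\leq\frac18$,
\begin{equation}\label{cubic}
\int_{\Sigma_\tau}\sw_*\sw^2\,dx\leq A^2\sup_{\Sigma_\tau}\rho^{2\delta}\sw_*\lesssim A^3\tau^{3\delta-\frac{n-1}2}\leq A^3\tau^{-\frac98}.
\end{equation}

\medskip

\noindent\textbf{Step 2: The energy.}
For $F=\Lambda h$ consider the vector field
\[
J^A=g^{AB}\la D_BF,\partial_tF\ra-\tfrac12(\partial_t)^A\Bigl(g^{BC}\la D_BF,D_CF\ra-2\la\mathring RF,F\ra\Bigr).
\]
The operator $\mathring R$ is symmetric and independent of $t$, and $\partial_t$ commutes with $D$. Hence
\[
D_AJ^A=\la P_hF,\partial_tF\ra+(D_AH^{AB})\la D_BF,\partial_tF\ra-\tfrac12(\partial_tH^{BC})\la D_BF,D_CF\ra .
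\]
We have $\|DF\|_{L^2(K)}\lesssim\sw$ and $|H|+|DH|\lesssim\sw_*$. So \eqref{NL1} gives
\[
\int_K|D_AJ^A|\lesssim\sw_*\sw^2 .
\]
The flux density through $\Sigma_\tau\times K$ is $-J^0+\sum_i\partial_{x_i}\Phi\,J^i$. Its integral over $K$ equals
\[
\tfrac12\|\partial F\|_{L^2(K)}^2+\la\partial_x\Phi\cdot\partial_xF,\partial_tF\ra_{L^2(K)}+\tfrac12\la LF,F\ra_{L^2(K)}+O(\sw_*\sw^2).
\]
By \eqref{Phi} and Lemma \ref{coercive}, the sum over all $\Lambda$ of the first three terms is comparable to $\se^2$. We apply the divergence theorem between $\Sigma_1\times K$ and $\Sigma_T\times K$. By \eqref{initbound} and \eqref{cubic}, it gives
\begin{equation}\label{energy}
\|\se\|_{L^2(\Sigma_T)}^2\lesssim\eta^2+A^3+A^3\int_1^T\tau^{-\frac98}d\tau\lesssim\eta^2+A^3 .
\end{equation}

\medskip

\noindent\textbf{Step 3: The harmonic component.}
Let $w$ be a component of $\Omega^Iu$, $|I|\leq m$, in an orthonormal basis of $\sH$. We claim that
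\begin{equation}\label{source}
\bigl\|\Box w|_{\Sigma_\tau}\bigr\|_\sharp\lesssim A^2\tau^{\delta-1}.
\end{equation}
Estimate \eqref{sharp} gives
\[
\|\sw\,\sw_*\|_\sharp\lesssim A^2\tau^{2\delta-\frac{n-2}2},\qquad
\|\se\,\sw_*\|_\sharp+\|\sw\,\se_*\|_\sharp\lesssim A^2\tau^{\delta-\frac{n-2}2}.
\]
If $n\geq5$, then \eqref{source} follows from \eqref{NL1} and the first of these bounds. If $n=4$, we use \eqref{NL2}. The second bound handles its quadratic terms. For its cubic term, \eqref{pointwise} gives
\[
\|\sw\,\sw_*^2\|_\sharp\lesssim A\tau^{\delta-\frac32}\cdot A^2\tau^{2\delta-1}\leq A^2\tau^{\delta-1}.
\]
This proves \eqref{source}.

On $\Sigma_1$ we have $|w|+\jx|\partial_tw|\lesssim\eta\jx^{-n/2}$. Lemma \ref{lowenergy} therefore shows that, for all $R\geq T$,
\[
\|\su\|_{L^2(\Sigma_T\cap B_R)}\lesssim\eta\sqrt{\log(2R)}+A^2T^\delta\lesssim\eta R^{\delta/2}+A^2T^\delta .
\]
Summing over the radii $R=2^jT$ yields
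\begin{equation}\label{harmonic}
\|\rho^{-\delta}\su\|_{L^2(\Sigma_T)}\lesssim\sum_{j\geq0}(2^jT)^{-\delta}\bigl(\eta\,(2^jT)^{\delta/2}+A^2T^\delta\bigr)\lesssim\eta+A^2 .
\end{equation}
The proposition follows from \eqref{splitnorm}, \eqref{energy} and \eqref{harmonic}.
\end{proof}

\subsection{Statement and proof of the main result}

\begin{theorem}[Main Theorem]\label{detail}
Let $(\gamma,\kappa)$ satisfy Assumption \ref{A4} with $\eps$ sufficiently small. Then the data \eqref{gaugedata} have a smooth solution $h=u+v$ of \eqref{system} on $\{t\geq1\}$, with $\sup_\tau X(\tau)\lesssim\eps$ and
\begin{equation}\label{rates}
\begin{split}
|\partial h|_{m+2}+|v|_{m+2}&\lesssim\eps\,(t+|x|)^{-\frac{n-1}2},\\
|u|_{m+2}&\lesssim\eps\,(t+|x|)^{\delta-\frac{n-1}2}.
\end{split}
\end{equation}
For $|x|\leq t/3$ both rates improve by a factor $t^{-1/2}$. The metric $g=\hat g+h$ is Ricci-flat and future causally geodesically complete.
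\end{theorem}

\begin{proof}
For $R\geq1$ let $h^R$ be the solution given by (F1) for the data $\chi(|x|/R)(h_0,h_1)$. These data need not satisfy the constraints. By Proposition \ref{initial} below, $h^R$ satisfies \eqref{initbound} with $\eta\lesssim\eps$, uniformly in $R$.

Enlarge $C_0$ so that $X(1)\leq C_0\eta$. Take $\eps$ so small that $4C_0\eta\leq A_0$ and $(4C_0\eta)^{3/2}\leq\eta$. If $X\leq4C_0\eta$ on an interval $[1,T]$, then Proposition \ref{apriori} gives $X\leq2C_0\eta$ there. Since $X$ is continuous, $X\leq2C_0\eta$ on all of $[1,T_*)$. Now \eqref{pointwise} and (F1) show that $T_*=\infty$.

By finite propagation speed, on each compact set $h^R$ is independent of $R$ for large $R$. The limit $h$ is a smooth solution with the data \eqref{gaugedata}. It inherits the bound on $X$ by Fatou's lemma. The rates follow from Corollary \ref{bilinear}, since $|x|\leq t/3$ implies $|x|\leq\tau$. Causal curves move with bounded speed, so $\{t\geq1\}$ is the future domain of dependence of $\{t=1\}$. Then (F2) gives $\Ric(g)=0$.

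Finally, let $c(\lambda)$ be a future directed causal geodesic in $\{t\geq1\}$. Then $|\dot c|\leq2\dot t$. Since $D\,dt=0$, the geodesic equation and \eqref{rates} give
\[
|\ddot t|\lesssim|Dh|\,|\dot c|^2\lesssim t^{-\frac{11}8}\,\dot t^{\,2},\qquad\text{hence}\qquad\Bigl|\frac{d}{dt}\log\dot t\Bigr|\lesssim t^{-\frac{11}8}.
\]
So $\dot t$ is bounded. Thus $c$ has bounded speed in the complete Riemannian metric $dt^2+dx^2+k$, and it exists for all positive $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{detail} also to $(\gamma,-\kappa)$ and reflect $t\mapsto2-t$. The reflection is compatible with \eqref{gaugedata}, so the two solutions join to a smooth vacuum metric on $M$ with the stated decay. This metric is causally geodesically complete in both directions, and $\{t=1\}$ is a Cauchy hypersurface. A timelike geodesically complete spacetime has no proper smooth extension, so this development is the maximal one.
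\end{proof}

\section{Estimates on the initial hypersurface}\label{sec:data}

It remains to verify \eqref{initbound}. The boosts involve time derivatives of high order, multiplied by powers of $x$. So we must check that these derivatives, computed from the equation, decay fast enough.

\begin{Prop}\label{initial}
Let Assumption \ref{A4} hold with $\eps$ sufficiently small, and let $R\geq1$. The solution $h$ of \eqref{system} with data $\chi(|x|/R)(h_0,h_1)$ satisfies \eqref{initbound} with $\eta\lesssim\eps$, uniformly in $R$.
\end{Prop}

\begin{proof}
\textbf{Step 1: Rules for the norms \eqref{datanorm}.}
Derivatives $\partial_x$ and tensor products preserve fibrewise parallel tensors, and $\nabla$ annihilates them. Hence
\begin{equation}\label{rules}
\begin{gathered}
{}[\bar DT]_{\beta+1,\ell-1}\lesssim[T]_{\beta,\ell},\\
[T_1\otimes T_2]_{\beta_1+\beta_2,\ell}\lesssim[T_1]_{\beta_1,\ell}\,[T_2]_{\beta_2,\ell}.
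\end{gathered}
\end{equation}
Let $\Psi(h)$ be one of $g$, $g^{-1}$, $1/g^{00}$. If $T'$ is fibrewise parallel, then so is $\Psi(T')$. Writing $\Psi(T)=\Psi(T')+(\Psi(T)-\Psi(T'))$, we see that $[\Psi(T)]_{0,\ell}\lesssim1$ when $[T]_{0,\ell}$ is small. Also $[\chi(|x|/R)]_{0,N+1}\lesssim1$ uniformly in $R$.

\medskip

\noindent\textbf{Step 2: Time derivatives.}
We claim that, at $t=1$,
\begin{equation}\label{jets}
[\partial_t^jh]_{\frac n2+j,\,N+1-j}\lesssim\eps,\qquad0\leq j\leq N+1 .
\end{equation}
For $j=0,1$ this follows from \eqref{gaugedata} and Step 1. For $j\geq2$ we argue by induction. Solve the equation $\cP(g)=0$, in the form \eqref{reduced}, for $\partial_t^2h$, and apply $\partial_t^{j-2}$.

Consider first the terms that do not involve $\mathcal R$. Each is a contraction of parallel tensors, factors $\Psi(h)$, and at least one factor $\bar D^l\partial_t^ih$ with $i<j$. The numbers $l+i$ add up to $j$. By the induction hypothesis and \eqref{rules}, these terms obey \eqref{jets}.

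The other terms contain a factor $\partial_t^i\mathcal R(y,h)$ with $i\leq j-2$. For $l\leq i$ choose decompositions $\partial_t^lh=T_l'+T_l''$ as in \eqref{datanorm}, and put $p=\sum_{l\leq i}(t-1)^lT_l'/l!$. Then $\mathcal R(y,p)=0$ near $t=1$, by \eqref{parallel}. Hence
\[
\partial_t^i\mathcal R(y,h)=\partial_t^i\bigl(\mathcal R(y,h)-\mathcal R(y,p)\bigr).
\]
At $t=1$, the right hand side and its $\bar D$-derivatives of order at most $N+1-j$ are bounded by the $T_l''$ and their derivatives. They are therefore $O(\eps\jx^{-N})$. This proves \eqref{jets}.

\medskip

\noindent\textbf{Step 3: Monomials.}
The operator $\partial^\alpha\Omega^I$ is a sum of terms $q(t,x)\partial^{\alpha'}$, where $q$ is a polynomial of degree $i\leq m$ and $|\alpha'|=|\alpha|+i$. Let $|\alpha|+2|I|+j\leq N+1$. By \eqref{jets}, at $t=1$ the tensor $\partial^\alpha\Omega^Ih$ is the sum of two parts:
\begin{itemize}
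\item a fibrewise parallel tensor of size $O(\eps\jx^{-\frac n2-|\alpha|})$;
\item a tensor whose $\nabla$-derivatives up to order $j$ are $O(\eps\jx^{m-N})$.
\end{itemize}
Since $m-N\leq-\frac n2-1$, we obtain $|h|_{N+1}\lesssim\eps\jx^{-\frac n2}$ and $|\partial h|_N\lesssim\eps\jx^{-\frac n2-1}$. Fibrewise parallel tensors lie in $\sH$, so only the second part contributes to $v$. Thus $|v|_{N+1}\lesssim\eps\jx^{-\frac n2-1}$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKWW} B. Ammann, K. Kr\"oncke, H. Weiss and F. Witt, \emph{Holonomy rigidity for Ricci-flat metrics}, Math. Z. 291 (2019).

\bibitem{ABWY} L. Andersson, P. Blue, Z. Wyatt and S.-T. Yau, \emph{Global stability of spacetimes with supersymmetric compactifications}, Anal. PDE 16 (2023).

\bibitem{CCL} Y. Choquet-Bruhat, P. T. Chru\'sciel and J. Loizelet, \emph{Global solutions of the Einstein--Maxwell equations in higher dimensions}, Classical Quantum Gravity 23 (2006).

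\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem{DWW} X. Dai, X. Wang and G. Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. 161 (2005).

\bibitem{GH} D. Grieser and E. Hunsicker, \emph{A parametrix construction for the Laplacian on $\mathbb Q$-rank 1 locally symmetric spaces}, in: Fourier Analysis, Birkh\"auser, 2014.

\bibitem{GTV} D. Grieser, M. Talebi and B. Vertman, \emph{Spectral geometry on manifolds with fibred boundary metrics I: Low energy resolvent}, J. \'Ec. polytech. Math. 9 (2022).

\bibitem{Ho91} L. H\"ormander, \emph{On the fully non-linear Cauchy problem with small data II}, in: Microlocal Analysis and Nonlinear Waves, IMA Vol. Math. Appl. 30, Springer, 1991.

\bibitem{Ho97} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.

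\bibitem{HSW} C. Huneau, A. Stingo and Z. Wyatt, \emph{The global stability of the Kaluza--Klein spacetime}, arXiv:2307.15267.

\bibitem{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{LM} P. G. LeFloch and Y. Ma, \emph{Nonlinear stability of self-gravitating massive fields}, Ann. PDE 10 (2024).

\bibitem{LZ} T. Li and Y. Zhou, \emph{Nonlinear wave equations}, Springer, 2017.

\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).

\bibitem{Nor} J. Nordstr\"om, \emph{Ricci-flat deformations of metrics with exceptional holonomy}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem{Pen} R. Penrose, \emph{On the instability of extra space dimensions}, in: The Future of Theoretical Physics and Cosmology, Cambridge University Press, 2003.

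\bibitem{Ri} H. Ringstr\"om, \emph{The Cauchy problem in general relativity}, European Mathematical Society, 2009.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{Wy} Z. Wyatt, \emph{The weak null condition and Kaluza--Klein spacetimes}, J. Hyperbolic Differ. Equ. 15 (2018).

\bibitem{YZ} B. T. Yordanov and Q. S. Zhang, \emph{Finite time blow up for critical wave equations in high dimensions}, J. Funct. Anal. 231 (2006).

\end{thebibliography}

\end{document}
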